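\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage{times}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\def\one{\mathbf{1}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\FF{\mathbb{F}}
\def\EE{\mathcal{E}}
\def\CC{\mathcal{C}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Knapp Examples and the Inverse Problem for the Mockenhaupt-Mitsis-Bak-Seeger Restriction Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an inverse theorem for the general $L^2$ Fourier restriction theorem of Mockenhaupt, Mitsis, Bak and Seeger: when the endpoint exponent exceeds $4$, every near-extremizer correlates with an arithmetic Knapp example. In that range this characterizes the measures for which the restriction theorem is sharp. The inverse theorem fails whenever the exponent is less than $4$. We also construct a set of integers that contains no large sumset, and hence no parallelepiped of large dimension, yet is not a $\Lambda(p)$ set for any $p>0$.
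\end{abstract}

\section{Introduction}

For a finite Borel measure $\mu$ on $\RR^d$ and $f\in L^1(\mu)$, write
$$
\wh{f d\mu}(\xi)=\int e^{-2\pi i x\cdot\xi}f(x)\,d\mu(x)\qquad\forall \xi\in\RR^d .
$$
We write $X\lesssim Y$ when $X$ is at most a constant multiple of $Y$, and $X\approx Y$ when $X\lesssim Y\lesssim X$. The sumset of $P$ and $P'$ is $P+P'=\{a+a':a\in P,\ a'\in P'\}$.

This paper asks what a measure must look like if the following theorem is sharp for it.

\begin{thm}\label{mmbs}
Let $0<\beta\le\alpha<d$, and let $\mu$ be a Borel probability measure on $\RR^d$ with
\begin{align}
\label{A} \mu(B(x,r))&\lesssim r^{\alpha}\quad\forall x\in\RR^d,\ r>0,\\
\label{B} |\wh\mu(\xi)|&\lesssim(1+|\xi|)^{-\beta/2}\quad\forall\xi\in\RR^d .
\end{align}
Put $p_*=(4d-4\alpha+2\beta)/\beta$. For every $p\ge p_*$,
\begin{equation}\label{res}
\|\wh{fd\mu}\|_p\lesssim\|f\|_{L^2(\mu)}\qquad\forall f\in L^2(\mu).
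\end{equation}
For $p=p_*$, the norm on the left may be replaced by the Lorentz norm of $L^{p_*,2}$.
\end{thm}

The range $p>p_*$ is due to Mockenhaupt \cite{mock} and Mitsis \cite{mit}. The endpoint, in its Lorentz form, is due to Bak and Seeger \cite{BS}. For the sphere one recovers the Stein-Tomas theorem, and Knapp's example of a small cap shows that $p_*$ cannot be lowered.

Hambrook and {\L}aba \cite{HL} found a substitute for the cap on the real line, namely a multi-scale arithmetic progression planted in a random Cantor set (see also Chen \cite{chen}). In \cite{HL2} they stacked spherical caps along such a progression and obtained sharpness for $d-1<\beta\le\alpha<d$. Fraser, Hambrook and Ryou \cite{FHR} reached all dimensions and parameters by using lattices from number fields. In the other direction, there are measures that satisfy \eqref{res} well below $p_*$ \cite{CS,LW,SS}, and better ranges follow from further hypotheses on convolution powers, the Fourier spectrum or $L^q$ dimensions \cite{CFO1,CFO2,chen2}.

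All of these sharpness proofs put an additively structured piece into the measure. This leaves the converse question: is such a piece the only possible reason for sharpness? We are not aware of an earlier result of this kind for general measures. To state one, we need a notion of Knapp example that does not refer to a particular construction.

\begin{defn}
Let $0<\delta\le1$ and $A\ge1$. An \emph{$A$-Knapp set at scale $\delta$} for $\mu$ is a set $K=\delta(P+[0,1)^d)$, where $P\subseteq\ZZ^d$ and
$$
|P+P|\le A\,\delta^{\beta/2-\alpha},\qquad \mu(K)\ge A^{-1}\delta^{\beta/2}.
$$
\end{defn}

By \eqref{A}, such a set has $|P|\gtrsim A^{-1}\delta^{\beta/2-\alpha}$, so $|P+P|\lesssim A^2|P|$. By Freiman's theorem \cite{TV}, $P$ fills a proportion $c(A)>0$ of a generalized arithmetic progression of rank at most $C(A)$. Up to discretization, Knapp's cap is an $O(1)$-Knapp set, and the sets used in \cite{HL2} are $\delta^{-o(1)}$-Knapp sets. Our main result is that for $p_*>4$ there is no other way to come close to equality in Theorem \ref{mmbs}.

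\begin{thm}\label{inverse}
Let $\mu$ be as in Theorem \ref{mmbs}, and suppose $p_*>4$. There is a constant $C=C(d,\alpha,\beta)$ with the following property. If $0<\epsilon\le1/2$ and $\|\wh{fd\mu}\|_{p_*}\ge\epsilon\|f\|_{L^2(\mu)}>0$, then there are an $A$-Knapp set $K$ with $A\lesssim\epsilon^{-C}$ and a point $\xi\in\RR^d$ such that
\begin{equation}\label{corr}
\Big|\int_K e^{-2\pi ix\cdot\xi}f(x)\,d\mu(x)\Big|\ge A^{-1}\mu(K)^{1/2}\|f\|_{L^2(\mu)} .
\end{equation}
Conversely, every $A$-Knapp set $K$ satisfies $\|\wh{\one_Kd\mu}\|_{p_*}\gtrsim A^{-4}\|\one_K\|_{L^2(\mu)}$.
\end{thm}

The hypothesis $p_*>4$ means $\alpha+\beta/2<d$. It holds, for example, whenever $\alpha<2d/3$. Because the dependence on $\epsilon$ is polynomial, the proof also determines when the exponent $p_*$ is sharp for a given measure. Let $p(\mu)$ be the infimum of the $p$ for which \eqref{res} holds. Let $\kappa(\mu)$ be the infimum of the $\kappa>0$ such that $\mu$ has $\delta^{-\kappa}$-Knapp sets at arbitrarily small scales $\delta$.

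\begin{thm}\label{char}
Let $\mu$ be as in Theorem \ref{mmbs}, and suppose $p_*>4$. Then
$$
C^{-1}\kappa(\mu)\le p_*-p(\mu)\le C\kappa(\mu),\qquad C=C(d,\alpha,\beta).
$$
In particular, the range $p\ge p_*$ is sharp for $\mu$ if and only if $\kappa(\mu)=0$.
\end{thm}

\begin{cor}\label{regular}
Let $\mu$ be as in Theorem \ref{mmbs}, with $d=1$ and $p_*>4$. If the support of $\mu$ is compact and has Assouad dimension less than $1$, then \eqref{res} holds for some $p<p_*$.
\end{cor}

Thus Theorem \ref{mmbs} is never sharp for an Ahlfors regular measure of dimension $\alpha<2/3$ on the line.

The number $4$ in Theorem \ref{inverse} is the true threshold.

\begin{thm}\label{below}
Let $0<\beta\le\alpha<d$ and $p_*<4$. There are a compactly supported probability measure $\nu$ satisfying \eqref{A} and \eqref{B}, and unit vectors $f_l\in L^2(\nu)$, such that $\|\wh{f_ld\nu}\|_{p_*}\gtrsim1$ and
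$$
\lim_{l\to\infty}\ \sup_K\ \nu(K)^{-1/2}\int_K|f_l|\,d\nu=0\qquad\forall A\ge1 .
$$
The supremum is over the $A$-Knapp sets for $\nu$ at all scales.
\end{thm}

We do not know whether Theorem \ref{inverse} holds for $p_*=4$, or whether Theorem \ref{char} holds for $p_*\le4$.

The converse question has an older counterpart for sets of integers. A set $E\subseteq\ZZ$ is a $\Lambda(p)$ set, $p>0$, if $\|g\|_p\lesssim\|g\|_{p/2}$ for all trigonometric polynomials $g$ on $\TT=\RR/\ZZ$ with frequencies in $E$ (Rudin \cite{rudin}). For $p>2$ this is the discrete form of \eqref{res}, and the condition becomes weaker as $p$ decreases. The Knapp examples here are the parallelepipeds, the sets $\{a_1,b_1\}+\dots+\{a_n,b_n\}$ with $2^n$ elements. Fournier and Pigno \cite{FP} showed that a $\Lambda(1)$ set cannot contain them for all $n$. Hare \cite{hare} extended this to all $p>0$, and deduced from it the arithmetic properties previously known only for $p>2$. To our knowledge it has remained open whether the absence of large parallelepipeds forces the $\Lambda(p)$ property for some $p>0$. It does not, even under a stronger hypothesis.

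\begin{thm}\label{lambda}
There are an integer $s$ and a set $E\subseteq\ZZ$ such that $E$ contains no sumset $X+Y$ with $|X|=|Y|=s$, and $E$ is not a $\Lambda(p)$ set for any $p>0$.
\end{thm}

Such a set contains no parallelepiped of dimension $2\lceil\log_2s\rceil$. By contrast, a set with no sumset $X+Y$ with $|X|=2$, $|Y|=s$ is $\Lambda(4)$.

We now describe the proofs. A near-extremizer in Theorem \ref{mmbs} selects a scale $R=1/\delta$, and its Fourier transform has a large fourth moment on a cube of side $R$. That alone gives no useful structure, because $f$ might be spread over a set $T$ much heavier than a Knapp set. The main step, Lemma \ref{key}, excludes this. The fourth moment counts additive quadruples in $T$, so it can only increase when one of the four points is allowed to range over all of $\mu$, and then \eqref{B} applies. Once $T$ is known to have mass about $\delta^{\beta/2}$, its additive energy is nearly maximal, and the Balog-Szemer\'edi-Gowers theorem produces $K$. For curved surfaces, conclusions like \eqref{corr} are known as refined Stein-Tomas estimates and are proved from the geometry of the surface; see \cite{MVV}. Additive inverse theorems were applied to near-extremizers of the Hausdorff-Young inequality by Christ \cite{christ}, and the positivity of even moments is used in \cite{chen2,HL}.

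Theorem \ref{below} transplants to $\RR^d$ the cone in $\FF_q^3$, together with the Gauss sum example for it from Mockenhaupt and Tao \cite{MT}. For Theorem \ref{lambda} we use the large Fourier coefficients of a random measure with few atoms, a variant of Ruzsa's niveau sets \cite{ruzsa}. A high convolution power of that measure lives on a small part of the circle, and its spectrum essentially lies in this set. Rudin's inequality for dissociated sets shows that the set contains no large sumset.

Sections \ref{s-num}--\ref{s-exp} prove Theorems \ref{inverse} and \ref{char} and Corollary \ref{regular}. Sections \ref{s-nu}--\ref{s-fl} prove Theorem \ref{below}, and Sections \ref{s-gamma}--\ref{s-E} prove Theorem \ref{lambda}.

\section{The numbers $\delta$, $\eta$, $M$, $N$ and the energy $\EE$}\label{s-num}

Until the end of Section \ref{s-exp}, $\mu$ is as in Theorem \ref{mmbs} and $p_*>4$. Implied constants may depend on $d,\alpha,\beta$ and the constants in \eqref{A} and \eqref{B}. The letter $C$ denotes a constant that depends only on $d,\alpha,\beta$ and may change at each appearance.

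Given $R\ge1$, put
$$
\delta=R^{-1},\qquad \eta=R^{-\beta/2},\qquad M=R^{d-\alpha+\beta/2},\qquad N=R^{\alpha-\beta/2}.
$$
A Knapp set at scale $\delta$ consists of about $N$ cubes and has mass about $\eta$. We have
$$
\eta=M^{-2/p_*}=N\delta^\alpha,\qquad R^{d-\alpha}=M\eta,\qquad R^d=MN .
$$
For $P\subseteq\ZZ^d$ write $K(P)=\delta(P+[0,1)^d)$.

Let $\Phi(\xi)=e^{-\pi|\xi|^2}$, so that $\wh\Phi=\Phi$. By \eqref{A} and Schur's test, for every $\xi_0$,
\begin{equation}\label{L2}
\begin{split}
\int|\wh{fd\mu}(\xi)|^2\Phi\Big(\frac{\xi-\xi_0}{R}\Big)d\xi
&\le R^d\iint\Phi(R(x-y))|f(x)f(y)|\,d\mu(x)d\mu(y)\\
&\lesssim R^{d-\alpha}\|f\|^2_{L^2(\mu)}.
\end{split}
\end{equation}
For a finite positive measure $\lambda$, define
\begin{equation}\label{energy}
\EE(\lambda)=\int|\wh\lambda(\xi)|^4\Phi(\xi/R)\,d\xi
=R^d\int\Phi(R(x_1+x_2-x_3-x_4))\prod_{i=1}^4d\lambda(x_i).
\end{equation}
Expanding the fourth power in the same way, we find for every cube $Q$ of side $R$ that
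\begin{equation}\label{major}
\int_Q|\wh{fd\mu}|^4\lesssim\EE(|f|\mu).
\end{equation}
If $w(n)=\lambda(K(\{n\}))$ for $n\in\ZZ^d$, then
\begin{equation}\label{discrete}
\EE(\lambda)\approx R^d\|w*w\|_{\ell^2}^2 .
\end{equation}
For the lower bound, keep in \eqref{energy} only the cubes with $n_1+n_2=n_3+n_4$. For the upper bound, note that by Cauchy-Schwarz the cubes with $n_1+n_2-n_3-n_4=h$ have total weight at most $\|w*w\|_{\ell^2}^2$, and sum over $h$ using the decay of $\Phi$.

\section{The cube $Q$}

We first pass from a large level set to a large fourth moment on one cube.

\begin{lemma}\label{local}
Let $\|f\|_{L^2(\mu)}=1$, $R\ge1$ and $0<\epsilon\le1/2$. Suppose $|\wh{fd\mu}|\ge\epsilon\eta^{1/2}$ on a set $S$ with $\epsilon M\le|S|\le M$. Then some cube $Q$ of side $R$ satisfies
$$
\int_Q|\wh{fd\mu}|^4\gtrsim\epsilon^CM\eta^2 .
$$
\end{lemma}

\begin{proof}
Choose $g$ with $|g|=\one_S$ and $g\,\wh{fd\mu}\ge0$. Then
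$$
\epsilon^2M\eta^{1/2}\le\int g\,\wh{fd\mu}=\int\wh g f\,d\mu\le\|\wh g\|_{L^2(\mu)}.
$$
Tile $\RR^d$ by cubes $Q'$ of side $R'=B\epsilon^{-8/\beta}R$, where $B$ is a large constant. Write $g=\sum g\one_{Q'}$ and expand $\|\wh g\|^2_{L^2(\mu)}$. By \eqref{B}, the pairs of cubes that do not touch contribute
$$
O\big(M^2(R')^{-\beta/2}\big)=O\big(B^{-\beta/2}\epsilon^4M^2\eta\big),
$$
which is at most $\frac12\epsilon^4M^2\eta$ if $B$ is large. For the remaining pairs we use Cauchy-Schwarz and the dual form of \eqref{res}. This gives
$$
\epsilon^4M^{2-2/p_*}\lesssim\sum_{Q'}\|\wh{g\one_{Q'}}\|_{L^2(\mu)}^2
\lesssim\sum_{Q'}|S\cap Q'|^{2-2/p_*}\le M\max_{Q'}|S\cap Q'|^{1-2/p_*}.
$$
So $|S\cap Q'|\gtrsim\epsilon^CM$ for some $Q'$. Covering $Q'$ by $O(\epsilon^{-C})$ cubes of side $R$, we find one with $|S\cap Q|\gtrsim\epsilon^CM$, and the lemma follows.
\end{proof}

\section{An upper bound on $\EE(\one_T\mu)$}

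The next lemma says that only sets of mass about $\eta$ can have extremal energy at scale $\delta$.

\begin{lemma}\label{key}
Let $T$ be a Borel set with $m=\mu(T)>0$, and put $X=m/\eta$. Then
$$
\EE(\one_T\mu)\lesssim M\eta^2m^2\min\big(X,\ X^{-(1-4/p_*)}\big).
$$
\end{lemma}

\begin{proof}
Write $\lambda=\one_T\mu$ and $\EE=\EE(\lambda)$. We have $|\wh\lambda|\le m$, and \eqref{L2} gives
\begin{equation}\label{L2T}
\int|\wh\lambda(\xi)|^2\Phi(\xi/r)\,d\xi\lesssim mr^{d-\alpha}\qquad\forall r\ge1 .
\end{equation}
Hence $\EE\lesssim m^3M\eta=M\eta^2m^2X$. This proves the lemma when $X\le1$.

Suppose $X>1$. The last integrand in \eqref{energy} is positive and $\lambda\le\mu$, so we may replace $d\lambda(x_4)$ by $d\mu(x_4)$. Returning to the Fourier side, we get
\begin{equation}\label{three}
\EE\le\int|\wh\lambda(\xi)|^3|\wh\mu(\xi)|\Phi(\xi/R)\,d\xi .
\end{equation}
Put $\theta=d-\alpha-\beta/2$. Then $\theta>0$ because $p_*>4$, and $R^\theta=M\eta^2$. Let $L=X^{1/(\theta+\beta)}$. Since $X\le R^{\beta/2}$, we have $1\le L\le R$.

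Split the region $|\xi|\le R/L$ into the unit ball and dyadic shells $|\xi|\approx r$. By \eqref{B} and \eqref{L2T}, its contribution to \eqref{three} is
$$
\lesssim\sum_{\substack{1\le r\le 2R/L\\ r\text{ dyadic}}}r^{-\beta/2}\cdot m\cdot mr^{d-\alpha}\lesssim m^2(R/L)^\theta=M\eta^2m^2L^{-\theta}.
$$
By \eqref{B}, \eqref{L2T} and Cauchy-Schwarz, the region $|\xi|>R/L$ contributes
$$
\lesssim(R/L)^{-\beta/2}(mM\eta)^{1/2}\EE^{1/2}.
$$
Since $\EE$ is finite, it follows that
$$
\EE\lesssim M\eta^2m^2\big(L^{-\theta}+L^\beta X^{-1}\big)=2M\eta^2m^2X^{-\theta/(\theta+\beta)}.
$$
Finally, $\theta/(\theta+\beta)=1-4/p_*$.
\end{proof}

\section{The sets $P$ and $K$}

We use the Balog-Szemer\'edi-Gowers theorem in the following form \cite[Section 2.5]{TV}.

\begin{thm}\label{bsg}
There is an absolute constant $C_0$ such that the following holds. If $H\ge2$ and $P_0$ is a finite subset of an abelian group with $\|\one_{P_0}*\one_{P_0}\|_{\ell^2}^2\ge|P_0|^3/H$, then some $P\subseteq P_0$ satisfies $|P|\ge H^{-C_0}|P_0|$ and $|P+P|\le H^{C_0}|P_0|$.
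\end{thm}

\begin{lemma}\label{piece}
Let $\|f\|_{L^2(\mu)}\le1$ and $0<\epsilon\le1/2$. Suppose $\int_Q|\wh{fd\mu}|^4\ge\epsilon M\eta^2$ for a cube $Q$ of side $R$. Then there is $P\subseteq\ZZ^d$ with
$$
|P+P|\lesssim\epsilon^{-C}N,\qquad\int_{K(P)}|f|^2d\mu\gtrsim\epsilon^C .
$$
\end{lemma}

\begin{proof}
Let $T_j=\{2^{j-1}<|f|\le2^j\}$ and $m_j=\mu(T_j)$, and discard the $j$ with $m_j=0$. Put
$$
\rho_j=2^jm_j^{1/2}\le2,\qquad X_j=\frac{m_j}{\eta},\qquad e_j=\frac{\EE(\one_{T_j}\mu)}{M\eta^2m_j^2}.
$$
By \eqref{major} and the triangle inequality in $L^4(Q)$, we have $\epsilon^{1/4}\lesssim\sum_j\rho_je_j^{1/4}$.

For $i\in\ZZ$ let $J_i=\{j:2^i\le X_j<2^{i+1}\}$. On $J_i$ we have $\rho_j\approx2^j(2^i\eta)^{1/2}$ and $\rho_j\le2$, so summing a geometric series gives $\sum_{j\in J_i}\rho_j^{1/2}\lesssim1$. By Lemma \ref{key}, $e_j\lesssim2^{-(1-4/p_*)|i|}$ on $J_i$. Therefore $\sum_j(\rho_je_j^{1/4})^{1/2}\lesssim1$, and so $\rho_je_j^{1/4}\gtrsim\epsilon^{1/2}$ for some $j$. Fix this $j$. Using Lemma \ref{key} again,
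\begin{equation}\label{goodj}
\rho_j\gtrsim\epsilon^{1/2},\qquad e_j\gtrsim\epsilon^2,\qquad\epsilon^C\lesssim X_j\lesssim\epsilon^{-C}.
\end{equation}

Let $u(n)=\delta^{-\alpha}\mu(T_j\cap K(\{n\}))$. By \eqref{A}, \eqref{discrete} and \eqref{goodj},
$$
u\lesssim1,\qquad\|u\|_{\ell^1}\lesssim\epsilon^{-C}N,\qquad\|u*u\|_{\ell^2}^2\gtrsim\epsilon^CN^3 .
$$
For $t>0$, the function $u_0=u\one_{\{u<t\}}$ satisfies
$$
\|u_0*u\|_{\ell^2}\le\|u_0\|_{\ell^2}\|u\|_{\ell^1}\le t^{1/2}\|u\|_{\ell^1}^{3/2}.
$$
Choose $t\gtrsim\epsilon^C$ so that this is at most $\frac14\|u*u\|_{\ell^2}$. Then $u_1=u-u_0$ has $\|u_1*u_1\|_{\ell^2}\ge\frac12\|u*u\|_{\ell^2}$. Hence the set $P_0=\{u\ge t\}$ satisfies
$$
|P_0|\lesssim\epsilon^{-C}N,\qquad|P_0|^3\ge\|\one_{P_0}*\one_{P_0}\|_{\ell^2}^2\gtrsim\epsilon^CN^3 .
$$
Theorem \ref{bsg} gives $P\subseteq P_0$ with $|P|\gtrsim\epsilon^CN$ and $|P+P|\lesssim\epsilon^{-C}N$. We have
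$$
\mu(T_j\cap K(P))\ge t\delta^\alpha|P|\gtrsim\epsilon^C\eta\gtrsim\epsilon^Cm_j ,
$$
so $\int_{K(P)}|f|^2d\mu\gtrsim\epsilon^C\rho_j^2\gtrsim\epsilon^C$.
\end{proof}

\begin{lemma}\label{weak}
Under the hypotheses of Lemma \ref{local}, there are an $A$-Knapp set $K$ at scale $\delta=1/R$, with $A\lesssim\epsilon^{-C}$, and a point $\xi$ such that \eqref{corr} holds.
\end{lemma}

\begin{proof}
Take $Q$ from Lemma \ref{local}, so that $\int_Q|\wh{fd\mu}|^4\ge\epsilon_1M\eta^2$ with $\epsilon^C\lesssim\epsilon_1\le1/2$. We choose disjoint sets $P_1,P_2,\dots$ in turn. Let $f_i$ be the restriction of $f$ to the complement of $K(P_1\cup\dots\cup P_i)$, with $f_0=f$. As long as $\int_Q|\wh{f_id\mu}|^4\ge\epsilon_1M\eta^2/16$, apply Lemma \ref{piece} to $f_i$, and let $P_{i+1}$ be the resulting set with the points of $P_1\cup\dots\cup P_i$ removed.

Each step lowers $\|f_i\|^2_{L^2(\mu)}$ by $\gtrsim\epsilon^C$, so the process stops after $O(\epsilon^{-C})$ steps. By the triangle inequality in $L^4(Q)$, one of the sets $K=K(P_i)$ satisfies
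$$
\int_Q|\wh{f\one_Kd\mu}|^4\gtrsim\epsilon^CM\eta^2 .
$$
By \eqref{L2}, $\int_Q|\wh{f\one_Kd\mu}|^2\lesssim M\eta$. Hence $|\wh{f\one_Kd\mu}(\xi)|\gtrsim\epsilon^C\eta^{1/2}$ for some $\xi\in Q$. Cauchy-Schwarz now gives $\mu(K)\gtrsim\epsilon^C\eta$. Also $|P_i+P_i|\lesssim\epsilon^{-C}N$, and so $\mu(K)\lesssim\epsilon^{-C}\eta$ by \eqref{A}. These bounds prove the lemma.
\end{proof}

\section{A lower bound on $\|\wh{\one_Kd\mu}\|_p$}

\begin{lemma}\label{knapp}
If $K$ is an $A$-Knapp set at scale $\delta=1/R$ and $4\le p\le p_*$, then
$$
\|\wh{\one_Kd\mu}\|_p\gtrsim A^{-4}M^{1/p-1/p_*}\mu(K)^{1/2}.
$$
\end{lemma}

\begin{proof}
Let $K=K(P)$ and $\lambda=\one_K\mu$. The function $w*w$ in \eqref{discrete} is supported on $P+P$ and has sum $\mu(K)^2$. By Cauchy-Schwarz,
$$
\EE(\lambda)\gtrsim R^d\mu(K)^4/|P+P|\ge A^{-5}M\eta^4 .
$$
By \eqref{A} we have $\mu(K)\lesssim A\eta$, so \eqref{L2} gives $I:=\int|\wh\lambda|^2\Phi(\xi/R)\,d\xi\lesssim AM\eta^2$. By H\"older's inequality,
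$$
\|\wh\lambda\|_p^p\ge\EE(\lambda)^{(p-2)/2}I^{-(p-4)/2}\gtrsim A^{-3p}M\eta^p .
$$
Take $p$-th roots, and use $\mu(K)\lesssim A\eta$ and $\eta^{1/2}=M^{-1/p_*}$.
\end{proof}

We can now prove Theorem \ref{inverse}. Its last assertion is Lemma \ref{knapp} with $p=p_*$. For the first, normalize $\|f\|_{L^2(\mu)}=1$ and put $F=\wh{fd\mu}$. By the Lorentz estimate in Theorem \ref{mmbs},
$$
\epsilon^{p_*}\le\|F\|_{p_*}^{p_*}\lesssim\|F\|_{L^{p_*,\infty}}^{p_*-2}\|F\|_{L^{p_*,2}}^2\lesssim\|F\|_{L^{p_*,\infty}}^{p_*-2}.
$$
So some level set $S=\{|F|>t\}$ satisfies $t|S|^{1/p_*}\gtrsim\epsilon^C$. Here $|S|<\infty$, and $t\le1$ because $|F|\le1$. Choose $R\ge1$ so that $M=\max(|S|,1)$. Then $\epsilon^CM\lesssim|S|\le M$ and $t\gtrsim\epsilon^C\eta^{1/2}$, and Lemma \ref{weak} completes the proof.

\section{The exponent $p(\mu)$}\label{s-exp}

\begin{proof}[Proof of Theorem \ref{char}]
The $\delta$-cubes that meet a fixed ball of measure at least $1/2$ form a $\delta^{-d}$-Knapp set when $\delta$ is small. So $\kappa(\mu)\le d$, and the lower bound for $p_*-p(\mu)$ is trivial if $p(\mu)\le4$.

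Otherwise let $4<p<p(\mu)$. The map $f\mapsto\wh{fd\mu}$ is not bounded from $L^2(\mu)$ to $L^{p,\infty}$, since interpolation with $L^\infty$ would give $p(\mu)\le p$. Hence there are unit vectors $f$ and sets $S$ of arbitrarily large finite measure with $|\wh{fd\mu}|\ge|S|^{-1/p}$ on $S$. Apply Lemma \ref{weak} with $M=|S|$ and $\epsilon=M^{1/p_*-1/p}$. We obtain $A$-Knapp sets at arbitrarily small scales $\delta$ with $A\lesssim\delta^{-C(p_*-p)}$. Letting $p\to p(\mu)$ gives $\kappa(\mu)\le C(p_*-p(\mu))$.

For the upper bound, let $\kappa>\kappa(\mu)$. By Lemma \ref{knapp}, \eqref{res} fails for all $p\in[4,p_*]$ with
$$
(d-\alpha+\beta/2)(1/p-1/p_*)>4\kappa .
$$
If $p=4$ satisfies this inequality, then $p_*-p(\mu)\le C\kappa$. If it does not, then $\kappa\ge C^{-1}$ and the same bound is trivial.
\end{proof}

For Corollary \ref{regular} we invoke Shmerkin's inverse theorem \cite[Theorem 2.1]{shmerkin}. Applied with $q=2$ to two copies of the uniform measure on $P$, it yields the following.

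\begin{thm}\label{shm}
For all $\zeta>0$ and $D_0$ there are an integer $D\ge D_0$ and $\epsilon>0$ such that the following holds for all large multiples $n$ of $D$. Suppose $P\subseteq2^{-n}\ZZ\cap[0,1)$ satisfies $|P|>2^{\zeta n}$ and $|P+P|\le2^{\epsilon n}|P|$. Then there is an arc in $\TT$ of length at least $2^{D-n}$ such that $P$ meets at least $2^{(1-\zeta)D}$ of its $2^D$ equal subarcs.
\end{thm}

\begin{proof}[Proof of Corollary \ref{regular}]
After rescaling, the support lies in $[1/4,3/4]$. By hypothesis there is $a<1$ such that, for all $r>0$ and $k\ge1$, its part in any interval of length $r$ can be covered by $O(k^a)$ intervals of length $r/k$. Fix $0<\zeta<\min(1-a,\alpha-\beta/2)$ and a large $D_0$, and take $D$ and $\epsilon$ from Theorem \ref{shm}.

Suppose $p(\mu)=p_*$. By Theorem \ref{char} there are $\delta^{-o(1)}$-Knapp sets $K(P)$ with $\delta\to0$. Delete the cubes that miss the support. Both $|P|$ and $|P+P|$ are then $\delta^{\beta/2-\alpha+o(1)}$. Round $\delta P$ to the grid $2^{-n}\ZZ$, where $D$ divides $n$ and $\delta\le2^{-n}<2^D\delta$. This changes the two cardinalities by factors depending only on $D$, so Theorem \ref{shm} applies when $\delta$ is small. The rounded set lies within $2^{1-n}$ of the support. Hence $2^{(1-\zeta)D}=O(2^{aD})$, which is false if $D_0$ is large.
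\end{proof}

\section{The measure $\nu$}\label{s-nu}

We turn to Theorem \ref{below}, so now $d-\alpha<\beta/2$.

Let $l$ be a large odd prime and $q=l^d$. Identify the additive group of $\FF_q$ with $(\ZZ/l\ZZ)^d$. Consider the cone
$$
\CC=\{v\in\FF_q^3:v_3^2=v_1v_2\}.
$$
Fix representatives $(y,z)$ for the $q+1$ points of the projective line. Each nonzero $v\in\CC$ is uniquely of the form $t(y^2,z^2,yz)$ with $t\ne0$, so $|\CC|=q^2$. Put $\sigma(v)=\chi(t)$, where $\chi$ is the quadratic character, and put $\sigma(0)=0$.

\begin{lemma}\label{cone}
Every nontrivial character $\gamma$ of $\FF_q^3$ satisfies $|\sum_{v\in\CC}\gamma(v)|\le q$. At least $q^2-1$ characters satisfy $|\sum_{v\in\CC}\sigma(v)\gamma(v)|=q^{3/2}$.
\end{lemma}

\begin{proof}
Write $\gamma(v)=\gamma_0(a\cdot v)$, where $\gamma_0$ is a fixed nontrivial character of $\FF_q$, and let $G=a_1y^2+a_2z^2+a_3yz$. Sum first over $t$. The first sum equals $q(Z-1)$, where $Z\le2$ is the number of projective zeros of $G$. The second equals a Gauss sum, of modulus $q^{1/2}$, times $\sum_{(y,z)}\chi(G(y,z))$. The last sum is $\pm q$ if $G$ is a nonzero multiple of the square of a nonzero linear form, and there are $q^2-1$ such $G$.
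\end{proof}

Let $R$ be very large in terms of $l$, with $\eta$ and $M$ as in Section \ref{s-num}. Put
$$
R_1=q^{-1/(d-\alpha)}R,\qquad m=q\eta ,
$$
and choose positive integers $n$, $b$, $\omega$ with
$$
mn^d\approx R_1^{d-\alpha},\qquad nb\approx R_1,\qquad l\omega\approx R .
$$
Then $b^d\approx mR_1^\alpha$, which tends to infinity with $R$. Also $R/(lR_1)=l^{\alpha/(d-\alpha)}$. So we may assume $b\ge4l^2$ and $\omega\ge2nb$.

Let $H_n\ge0$ be the product Fej\'er kernel on $\TT^d$, with Fourier coefficients $\prod_i(1-|k_i|/n)_+$. Fix a nonnegative $\psi\in C_c^\infty(\RR^d)$ whose integer translates sum to $1$. Define
$$
F(x)=q^{-2}\sum_{v\in\CC}H_l(x-v_1/l)\,H_l(2lx-v_2/l)\,H_l(\omega x-v_3/l),
$$
$$
d\nu_l=m\,\psi(x)H_n(bx)F(x)\,dx .
$$
Define $F^\sigma$ and the signed measure $\nu_l^\sigma$ in the same way, with the factor $\sigma(v)$ inserted in the sum. Thus $|\nu_l^\sigma|\le\nu_l$.

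The frequencies of $mH_n(bx)F(x)$ are
\begin{equation}\label{freq}
k_1+2lk_2+bj+\omega k_3,\qquad k_1,k_2,k_3\in(-l,l)^d\cap\ZZ^d,\quad j\in(-n,n)^d\cap\ZZ^d .
\end{equation}
They are distinct because $b\ge4l^2$ and $\omega\ge2nb$. With $k=(k_1,k_2,k_3)$, the coefficient at \eqref{freq} is
\begin{equation}\label{coef}
m\,\wh{H_n}(j)\prod_{i=1}^3\wh{H_l}(k_i)\cdot q^{-2}\sum_{v\in\CC}e^{-2\pi ik\cdot v/l}.
\end{equation}
Since $\wh\psi$ is $1$ at $0$ and vanishes on the rest of $\ZZ^d$, this is also the value of $\wh{\nu_l}$ at \eqref{freq}. In particular $\nu_l$ has mass $m$.

Now let $l$ run through the large primes. Let $R=R(l)$ grow so quickly that $m(l)\le2^{-l}$ and the numbers $R_1(l)$, $R(l)$, listed in order of $l$, form a lacunary sequence. Set $\nu=\sum_l\nu_l$. Normalizing its mass affects only constants, so we work with $\nu$ as it stands.

\section{The ball condition and Fourier decay for $\nu$}

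Let $I$ be a cube of side $1/\omega$. As $x$ varies in $I$, the points $x$ and $2lx$ move by $O(1/l)$. We have the standard bound
\begin{equation}\label{fejer}
H_l(x)\lesssim l^d\prod_{i=1}^d(1+l\|x_i\|)^{-2},
\end{equation}
where $\|\cdot\|$ is the distance to $\ZZ$. Hence $\sum_{v_1}\sup_{x\in I}H_l(x-v_1/l)\lesssim q$, and similarly for $v_2$. Each pair $(v_1,v_2)$ admits at most two $v_3$. So on $I$ the function $F$ is bounded by a positive combination of translates of $H_l(\omega x)$, with total weight $O(1)$. Therefore
$$
F\lesssim q,\qquad\int_IF\lesssim\omega^{-d}.
$$
The majorant of $mH_n(bx)$ given by \eqref{fejer} is $O(R_1^{d-\alpha})$ and varies by at most a constant factor on $I$. Its integral over a cube of side $1/b$ is $O(mb^{-d})=O(R_1^{-\alpha})$. Using $qR_1^{d-\alpha}=R^{d-\alpha}$ and $\omega^{-d}\approx qR^{-d}$, we get
$$
\nu_l(B(x,r))\lesssim
\begin{cases}
R^{d-\alpha}r^d,& r\le1/R,\\
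R^{-\alpha}+R_1^{d-\alpha}r^d,&1/R\le r\le1/R_1,\\
R_1^{-\alpha}+m\min(r,1)^d,& r\ge1/R_1 .
\end{cases}
$$
With $h(t)=\min(t^{d-\alpha},t^{-\alpha})$, this gives
\begin{equation}\label{ball}
\nu_l(B(x,r))\lesssim r^\alpha\Delta_l(r),\qquad\Delta_l(r)=h(rR)+h(rR_1)+m .
\end{equation}
By lacunarity $\sum_l\Delta_l(r)\lesssim1$, so $\nu$ satisfies \eqref{A}.

The coefficients \eqref{coef} with $k\ne0$ are at most $m/q=R^{-\beta/2}$ in modulus by Lemma \ref{cone}, and their frequencies are $O(R)$. Those with $k=0$ have frequencies $O(R_1)$ and are at most $m$. Moreover $m\le R_1^{-\beta/2}$, because $d-\alpha<\beta/2$. Since $\wh\psi$ decays rapidly,
$$
|\wh{\nu_l}(\xi)|\lesssim R^{-\beta/2}(1+|\xi|/R)^{-d}+R_1^{-\beta/2}(1+|\xi|/R_1)^{-d}.
$$
Summing over $l$ and using lacunarity again, we see that $\nu$ satisfies \eqref{B}.

\section{The functions $f_l$}\label{s-fl}

Let $g_l=d\nu_l^\sigma/d\nu$. Then $|g_l|\le d\nu_l/d\nu\le1$, so $\|g_l\|_{L^2(\nu)}^2\le m$.

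Consider the analogue of \eqref{coef} for $\nu_l^\sigma$. Take the entries of $k$ in $(-l/2,l/2)$ and those of $j$ in $[-n/2,n/2]$, so that the Fej\'er coefficients are $\gtrsim1$. By Lemma \ref{cone}, $|\wh{g_ld\nu}|\gtrsim mq^{-1/2}$ at $\gtrsim q^2n^d\approx M$ points of $\ZZ^d$. Since $\nu$ has compact support, the Plancherel-P\'olya inequality bounds the $\ell^{p_*}(\ZZ^d)$ norm of $\wh{g_ld\nu}$ by a constant times its $L^{p_*}$ norm. Thus
$$
\|\wh{g_ld\nu}\|_{p_*}\gtrsim mq^{-1/2}M^{1/p_*}=m^{1/2}.
$$
Theorem \ref{mmbs} now shows that $\|g_l\|_{L^2(\nu)}\approx m^{1/2}$. Let $f_l=g_l/\|g_l\|_{L^2(\nu)}$. Then $\|\wh{f_ld\nu}\|_{p_*}\gtrsim1$.

Fix $A$, and let $K$ be an $A$-Knapp set for $\nu$ at an arbitrary scale $r$. By \eqref{ball},
$$
\int_K|g_l|\,d\nu\le\nu_l(K)\lesssim\min\big(m,\ Ar^{\beta/2}\Delta_l(r)\big).
$$
Define $r_l=q^{2/\beta}/R$, so that $r_l^{\beta/2}=m$. Since $\nu(K)\ge A^{-1}r^{\beta/2}$,
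\begin{equation}\label{nocorr}
\nu(K)^{-1/2}\int_K|f_l|\,d\nu\lesssim A^{3/2}\min\big((r_l/r)^{\beta/4},\ (r/r_l)^{\beta/4}\Delta_l(r)\big).
\end{equation}
Let $B>1$. If $r/r_l\notin[1/B,B]$, the right side is $O(A^{3/2}B^{-\beta/4})$. As $l\to\infty$ we have $r_lR\to\infty$, and $r_lR_1\to0$ because $2/\beta<1/(d-\alpha)$. So $\Delta_l(r)\to0$ uniformly for $r/r_l\in[1/B,B]$. Letting $l\to\infty$ and then $B\to\infty$ shows that \eqref{nocorr} tends to $0$ uniformly in $K$. This proves Theorem \ref{below}.

\section{The sets $\Gamma_k$}\label{s-gamma}

It remains to prove Theorem \ref{lambda}. The notation from here on is independent of the earlier sections, and $e(\theta)=e^{2\pi i\theta}$. Fix
$$
\tau=10^{-6},\qquad t=16/\tau,\qquad s=12^t .
$$
For a large integer $k$, put
$$
r=\frac{k}{250\tau^2},\qquad J=\binom{r+k-1}{k},\qquad N=kJ .
$$
Note that
\begin{equation}\label{J}
r^k/k!\le J\le(6r/k)^k\le(6\tau)^{-2k}.
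\end{equation}
Choose $\theta_1,\dots,\theta_r\in\TT$ independently and uniformly at random, and define
$$
c(n)=\frac1r\sum_{j=1}^re(-n\theta_j),\qquad\Gamma_k=\{n\in\ZZ:|n|\le N,\ |c(n)|\ge\tau\}.
$$

\begin{lemma}\label{free}
With probability tending to $1$ as $k\to\infty$, the set $\Gamma_k$ contains no sumset $X+Y$ with $|X|=|Y|=s$.
\end{lemma}

\begin{proof}
A set $X\subseteq\ZZ$ is dissociated if no nontrivial combination of its elements with coefficients $0,\pm1$ vanishes. Every element of a finite set is such a combination of the elements of a maximal dissociated subset. So any $3^t$ integers include a dissociated set of size $t$. For dissociated $X$ and complex $z_x$ we have Rudin's inequality
$$
\int_\TT\exp\Big(\re\sum_{x\in X}z_xe(-x\theta)\Big)d\theta\le\exp\Big(\frac12\sum_{x\in X}|z_x|^2\Big).
$$
It follows by applying $e^{ay}\le\cosh a+y\sinh a$, $|y|\le1$, to each factor and expanding the product.

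Let $\mathcal U$ be the family of functions
$$
u(\theta)=\frac1t\sum_{x\in X}\sigma_xe(-x\theta),
$$
where $X\subseteq[-2N,2N]$ is dissociated, $|X|=t$, and $\sigma_x\in\{\pm1,\pm i\}$. Let $\zeta$ have independent standard normal real and imaginary parts. By Rudin's inequality,
$$
\int_\TT e^{t|u|^2/4}\,d\theta=\mathbb E\int_\TT\exp\big(\sqrt{t/2}\,\re(\zeta u)\big)d\theta\le\mathbb E\,e^{|\zeta|^2/4}=2 .
$$
By Markov's inequality, the event
\begin{equation}\label{bad}
\frac1r\sum_{j=1}^r|u(\theta_j)|^2\ge\frac\tau2
\end{equation}
has probability at most $2^re^{-\tau tr/8}\le e^{-r}$. By \eqref{J}, for large $k$ we have $|\mathcal U|\le(20N)^t\le\tau^{-2kt}\le e^{r/2}$. So, with probability tending to $1$, \eqref{bad} fails for every $u\in\mathcal U$.

Suppose this is the case, and that $X+Y\subseteq\Gamma_k$ with $|X|=|Y|=s$. Translating $X$ and $Y$ in opposite directions, we may assume $0\in X$. Then $X,Y\subseteq[-2N,2N]$. Choose a dissociated $X'\subseteq X$ of size $t$. For each $y\in Y$ there is a vector $\sigma\in\{\pm1,\pm i\}^{X'}$ with
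$$
\re\big(\sigma_xc(x+y)\big)\ge\tau/2\qquad\forall x\in X'.
$$
At least $3^t$ elements of $Y$ share the same vector, and they include a dissociated set $Y'$ of size $t$. Let $u\in\mathcal U$ be given by $X'$ and this $\sigma$, and let $u'\in\mathcal U$ be given by $Y'$ with all coefficients $1$. Averaging over $X'\times Y'$ gives
$$
\re\frac1r\sum_{j=1}^ru(\theta_j)u'(\theta_j)\ge\frac\tau2 .
$$
By Cauchy-Schwarz, $u$ or $u'$ satisfies \eqref{bad}, a contradiction.
\end{proof}

\section{The measure $\rho$ and the polynomials $g_k$}

Let $\rho$ be the $k$-fold convolution power of $r^{-1}\sum_j\delta_{\theta_j}$, so that $\wh\rho(n)=c(n)^k$. There are $J$ multi-indices $m=(m_1,\dots,m_r)$ with $\sum m_j=k$, and
$$
\rho=\sum_mw_m\delta_{m_1\theta_1+\dots+m_r\theta_r},\qquad w_m=\frac{k!}{m!\,r^k}\ge\frac1{m!\,J}.
$$
Divide $\TT$ into $N$ equal arcs $I$. At most $J=N/k$ of them have positive $\rho$-measure.

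\begin{lemma}\label{arcs}
With probability at least $1-4/k$, at least $J/4$ of the arcs satisfy $\rho(I)\ge4^{-k}/J$.
\end{lemma}

\begin{proof}
The sum $\sum_m\binom{m_1}2$ is the coefficient of $z^k$ in $z^2(1-z)^{-r-2}$, which is $\binom{r+k-1}{k-2}$. So the average of $\sum_j\binom{m_j}2$ over all $m$ is $k(k-1)/(r+1)\le k$. Since $m_j!\le2^{\binom{m_j}2}$, at least half of the multi-indices have $m!\le4^k$, and hence $w_m\ge4^{-k}/J$.

For $m\ne m'$, the difference of the corresponding atoms is uniformly distributed on $\TT$. The expected number of pairs of atoms in a common arc is therefore at most $\binom J2\cdot2/N\le J/k$. With probability at least $1-4/k$ there are at most $J/4$ such pairs, and the lemma follows.
\end{proof}

For each large $k$, fix points $\theta_j$ for which the conclusions of Lemmas \ref{free} and \ref{arcs} both hold.

\begin{lemma}\label{diverge}
There are trigonometric polynomials $g_k$ with frequencies in $\Gamma_k$ such that
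$$
\lim_{k\to\infty}\frac{\|g_k\|_p}{\|g_k\|_{p/2}}=\infty\qquad\forall p\in(0,1].
$$
\end{lemma}

\begin{proof}
Fix a smooth even function $\phi\not\equiv0$, supported in $[-1/10,1/10]$, with $0\le\phi\le1$ and $\wh\phi\ge0$. Define
$$
h_k(\theta)=\sum_{n\in\ZZ}\phi(n/N)c(n)^ke(n\theta),\qquad g_k(\theta)=\sum_{n\in\Gamma_k}\phi(n/N)c(n)^ke(n\theta).
$$
By the definition of $\Gamma_k$ and \eqref{J},
\begin{equation}\label{error}
\|h_k-g_k\|_2^2\le3N\tau^{2k}\le3k\,6^{-2k}.
\end{equation}

By Poisson summation, $h_k=V*\rho$ with $V(\theta)=N\sum_{j\in\ZZ}\wh\phi(N(\theta+j))\ge0$. We have $V(\theta)\gtrsim N$ for $\|\theta\|\le1/N$, and $V(\theta)\lesssim_BN(1+N\|\theta\|)^{-B}$ for every $B$. Consequently
\begin{equation}\label{norms}
\|h_k\|_a^a\approx_aN^{a-1}\sum_I\rho(I)^a\qquad\forall a\in(0,1].
\end{equation}
The lower bound holds because $h_k\gtrsim N\rho(I)$ on $I$. For the upper bound, write $h_k=\sum_IV*(\one_I\rho)$ and use the subadditivity of $y\mapsto y^a$.

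Fix $p\in(0,1]$. The sum in \eqref{norms} has at most $N/k$ nonzero terms, so Cauchy-Schwarz gives
$$
\|h_k\|_{p/2}\lesssim_pk^{-1/p}\|h_k\|_p .
$$
By Lemma \ref{arcs} and \eqref{norms}, $\|h_k\|_p\gtrsim_pk^{1-1/p}4^{-k}$. Comparing this with \eqref{error}, we get $\|h_k-g_k\|_2=o(\|h_k\|_p)$. Hence $\|g_k\|_p\approx_p\|h_k\|_p$ and $\|g_k\|_{p/2}=o(\|h_k\|_p)$.
\end{proof}

\section{The set $E$}\label{s-E}

Write $N_k$ for the number $N$ that corresponds to $k$. Let $E$ be the union, over all large $k$, of the sets
$$
E_k=b_k(\Gamma_k+5N_k)\subseteq[4b_kN_k,\,6b_kN_k],
$$
where the positive integers $b_k$ satisfy $b_{k+1}>12b_kN_k$. Translating and dilating the frequencies of a polynomial does not change its $L^p$ norms. So by Lemma \ref{diverge}, $E$ is not $\Lambda(p)$ for any $p\le1$, and therefore not for any $p>0$.

Suppose $a_1+a_2=a_3+a_4$ with all $a_i\in E$, and let $k$ be the largest index for which some $a_i\in E_k$. The terms from earlier blocks add up to less than $b_k$ on each side. Reducing modulo $b_k$ shows that these terms have the same sum on both sides, and then so do the terms from $E_k$. Since $E_k\subseteq[4b_kN_k,6b_kN_k]$, the two sides have the same number of terms from $E_k$. Thus either all four terms lie in $E_k$, or $\{a_1,a_2\}=\{a_3,a_4\}$.

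Now suppose $X+Y\subseteq E$ with $|X|=|Y|=s$. For $x\ne x'$ in $X$ and $y\ne y'$ in $Y$, the identity
$$
(x+y)+(x'+y')=(x+y')+(x'+y)
$$
is not of the second kind, so its four terms lie in one block. Any two elements of $X+Y$ appear together in such an identity. Hence $X+Y$ lies in a single $E_k$. All differences of elements of $X$, and of $Y$, are then multiples of $b_k$. Undoing the dilation and translation produces a sumset of two $s$-element sets in $\Gamma_k$, contrary to Lemma \ref{free}. This proves Theorem \ref{lambda}.

\end{document}
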